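\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\avg}[1]{\langle#1\rangle}
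\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\poly}{poly}

\title{Polynomial-Time Preparation of Gibbs States of\\ Quantum Spin Glasses at Constant Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that a quantum computer can prepare the Gibbs state of the quantum \(p\)-spin glass in polynomial time, to any inverse polynomial trace distance, at every inverse temperature \(\beta\le 1/(25\sqrt p)\). The same holds for the quantum Heisenberg spin glass at a constant temperature, and for arbitrary \(k\)-local terms with random signs on a hypergraph of degree \(\Delta\) when \(\beta\le 1/(25\sqrt{k\Delta})\). Earlier algorithms for general qubit Hamiltonians require \(\beta=O(1/\Delta)\), which for the mean-field models means a temperature growing polynomially with the number of qubits. The main step is a Poincar\'e inequality for local observables, a restricted dual form of the integrated Bakry--\'Emery criterion. We prove it by expanding in one coupling at a time, as in the two-spin estimate that Wang introduced for the classical Sherrington--Kirkpatrick model. The inequality implies that slow cooling with a detailed-balance Lindbladian stays close to equilibrium.
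\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:introduction}

Mean-field quantum spin glasses, such as the Heisenberg spin glass \cite{BM80,SY93} and the quantum \(p\)-spin model \cite{ES14}, are standard ensembles of random local Hamiltonians. They have become a test case for the average-case complexity of preparing thermal states \cite{BCD24,ZKA25,NA26}. The expected picture is that dissipative quantum algorithms are efficient at high temperature and fail in the glass phase. To our knowledge, efficient preparation has not been proved for these models at any temperature independent of the system size.

We first fix the setting. Let \(P_1,\dots,P_m\) be deterministic Hermitian operators on \(n\) qubits with \(\norm{P_j}\le1\), where \(P_j\) is supported on a nonempty set \(S_j\subseteq[n]\) of at most \(k\) qubits. Let \(J_1,\dots,J_m\) be independent real random variables. We absorb the inverse temperature into the couplings and write
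\begin{equation}
    H=\sum_{j=1}^m J_jP_j,\qquad Z=\Tr e^{-H},\qquad \rho=\frac{e^{-H}}{Z}.
    \label{eq:model}
\end{equation}
We call \(H\) a \emph{spin glass at inverse temperature \(\beta\)} if \(J_j=\beta g_j\), where
\begin{equation}
    \E\, e^{tg_j}\le e^{v_jt^2/2}\quad\text{for all }t\in\R,
    \qquad\text{and}\qquad
    \max_{i\in[n]}\sum_{j\,:\,i\in S_j}v_j\le1.
    \label{eq:spin-glass}
\end{equation}
The first condition forces \(\E g_j=0\). In the \emph{quantum \(p\)-spin model}, \(k=p\), the \(P_j\) are all Pauli strings of weight \(p\), and the \(g_j\) are centered Gaussians of variance \(v_j=3^{-p}\binom{n-1}{p-1}^{-1}\).

The available algorithms for general noncommuting qubit Hamiltonians need the total strength \(\max_i\sum_{j:i\in S_j}|J_j|\) at a qubit to be below a constant \cite{RFA24,BLMT24,Ber26,BDP26}. In the \(p\)-spin model this sum has order \(\beta n^{(p-1)/2}\). The same obstacle was recently overcome for the fermionic Sachdev--Ye--Kitaev (SYK) model \cite{CZZ26}, by an argument that uses the anticommutation relations. Our main result overcomes it for qubits.

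\begin{theorem}
    \label{thm:main}
    Fix \(k\ge1\), and let \(H\) be a spin glass at inverse temperature
    \[
    0\le\beta\le\frac{1}{25\sqrt k}.
    \]
    There is a quantum algorithm that takes the terms \((J_j,P_j)_{j\le m}\) and \(\eps,\delta\in(0,1)\) as input, runs in time \(\poly(n,m,1/\eps,1/\delta)\), and, with probability at least \(1-\delta\) over the couplings, outputs a state \(\hat\rho\) with \(\norm{\hat\rho-\rho}_1\le\eps\).
\end{theorem}

Nothing is assumed about the geometry of the sets \(S_j\), or about commutation or stoquasticity of the terms. The algorithm starts from the maximally mixed state and runs a single-qubit Gibbs sampler while lowering the temperature. It also gives a polynomial-time quantum approximation scheme for \(Z\) (Corollary~\ref{cor:partition}).

\subsection{Technical Overview}
\label{subsec:overview}

Our argument has a parallel in Wang's proof \cite{Wan26} of a Poincar\'e inequality for the classical Sherrington--Kirkpatrick (SK) model. It uses the integrated Bakry--\'Emery criterion
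\begin{equation}
    \norm{\mathsf K X}^2\ge\gamma\,\langle X,\mathsf KX\rangle\quad\text{for all }X,
    \label{eq:integrated-be}
\end{equation}
where \(-\mathsf K\) is the generator, to turn the problem into one about inner products. Each inner product is then expanded in a single weak coupling. The linear term keeps its sign, so that the linear terms cancel in the sum over couplings. Terms of higher order are summable because \(\sum_j J_{ij}^2=O(1)\). Following \cite{Wan26}, we expand in one coupling at a time. Our estimate also resembles Wang's in that we work in a Hilbert space and do not put an absolute value on the linear term.

Two features of the quantum problem prevent a direct transcription. One cannot condition on \(n-2\) qubits to isolate a pair. Moreover, \([H,\sigma]\) has norm of order \(\sqrt n\) for a single-qubit Pauli operator \(\sigma\), already in two-body mean-field models. This is an obstacle to the operator-norm bounds on imaginary-time evolution that give \eqref{eq:integrated-be} for SYK \cite{CZZ26}. The inequality we prove is instead a restricted dual form of \eqref{eq:integrated-be}.

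\paragraph{Local Poincar\'e inequality.}
For a positive semidefinite \(\mathsf K\), inequality \eqref{eq:integrated-be} is equivalent to
\[
|\langle Y,X\rangle|^2\le\gamma^{-1}\norm{Y}^2\langle X,\mathsf KX\rangle\quad\text{for all }X\text{ and all }Y\perp\ker\mathsf K,
\]
since both say that \(\mathsf K\) has no eigenvalue in \((0,\gamma)\). The dual form can be proved for one \(Y\) at a time, and state preparation needs only those \(Y\) that come from local observables. Let \(\cP\) be the set of the \(3n\) single-qubit Pauli operators, and define
\[
\avg{X}=\Tr(\rho X),\qquad \norm{X}_\rho=\|\rho^{1/4}X\rho^{1/4}\|_2,\qquad \cD(X)=\sum_{\sigma\in\cP}\norm{[\sigma,X]}_\rho^2.
\]

\begin{theorem}[Local Poincar\'e Criterion]
    \label{thm:criterion}
    Let \(H\) be as in \eqref{eq:model}, and suppose that
    \begin{equation}
        \max_{i\in[n]}\sum_{j\,:\,i\in S_j}\kappa_j\le\frac1{8k},
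        \qquad\text{where}\quad
        \kappa_j=8\,|\E J_j|+2\bigl(\E\cosh(8J_j)-1\bigr).
        \label{eq:criterion}
    \end{equation}
    Let \(O\) be a deterministic operator supported on \(A\subseteq[n]\) with \(\norm O\le1\). There is a function \(M_O\ge0\) of the couplings with \(\E M_O^2\le k\,e^{2|A|/k}\) such that, simultaneously for all operators \(X\) on the \(n\) qubits,
    \[
    \bigl|\avg{XO}-\avg X\avg O\bigr|\le M_O\sqrt{\cD(X)}.
    \]
\end{theorem}

The test operator \(X\) may act on every qubit and may depend on the disorder. Condition \eqref{eq:criterion} charges the mean of a small coupling to first order and its fluctuation only to second order. We prove Theorem~\ref{thm:main} under this more general condition, which also allows deterministic terms such as weak external fields.

\begin{example}
    The following models satisfy \eqref{eq:criterion}. The first three are covered by Lemma~\ref{lem:subgaussian} after rescaling, and the last is a direct substitution.
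    \begin{itemize}
        \item The quantum \(p\)-spin model, for \(\beta\le1/(25\sqrt p)\).
        \item The Heisenberg spin glass \(H=\beta n^{-1/2}\sum_{i<i'}g_{ii'}\,\vec\sigma_i\cdot\vec\sigma_{i'}\) with standard Gaussian \(g_{ii'}\), for \(\beta\le1/107\). Here we use \(\norm{\vec\sigma_i\cdot\vec\sigma_{i'}}=3\).
        \item Any \(k\)-local model with uniform signs \(J_j=\pm\beta\) in which each qubit belongs to at most \(\Delta\) terms, for \(\beta\le1/(25\sqrt{k\Delta})\). This includes quantum Edwards--Anderson models in boxes of \(\mathbb Z^d\), with \(\beta\) of order \(d^{-1/2}\).
        \item Two-body models with uniform signs \(J_j=\pm\beta\) on the Erd\H{o}s--R\'enyi graph \(G(n,d/n)\), for \(d(\cosh8\beta-1)\le1/32\).
    \end{itemize}
\end{example}

To prove Theorem~\ref{thm:criterion}, we write \((O-\avg O)\rho\) as a sum of commutators \(\sum_\sigma[\sigma,V_\sigma]\) and bound the energy of the \emph{flow} \((V_\sigma)\). If no term of \(H\) touches \(A\), the flow is explicit. Otherwise we remove one term that touches \(A\) by a Dyson expansion. At order zero, this gives the same problem with one term fewer. At higher orders, the support of the removed term joins \(A\). The energy is a squared Hilbert norm, so the order-one term interferes with the order-zero term only through \(\E J_j\). Removing a term therefore multiplies the energy bound by \(1+O(\kappa_j)\). Under \eqref{eq:criterion}, an exponential potential absorbs both these factors and the growth of \(A\).

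\paragraph{Polynomial-time preparation.}
A small change of temperature perturbs \(\rho\) by a multiple of \((H-\avg H)\rho\), which is a linear combination of local perturbations. This leads to the chain of implications
\[
\begin{aligned}
    \text{local Poincar\'e inequality}
    &\Longrightarrow\text{local perturbations relax in polynomial time}\\
    &\Longrightarrow\text{slow cooling follows the Gibbs state in trace norm}.
\end{aligned}
\]
The first implication compares \(\cD\) with the Dirichlet form of an implementable Lindbladian, at polynomial cost. The second is a telescoping sum.

\begin{remark}
    We do not prove a spectral gap, or mixing from an arbitrary initial state. The running time is polynomial in \(1/\eps\), and we have not optimized its exponent or the constant \(25\). For two-body models, the temperature range in Theorem~\ref{thm:criterion} is optimal up to a constant factor (Remark~\ref{rem:sharp}).
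\end{remark}

\subsection{Related Work}
\label{subsec:related}

\paragraph{Quantum Gibbs samplers at high temperature.}
Efficiently implementable Lindbladians with exact detailed balance were constructed in \cite{CKG23,DLL25}. Fast mixing on lattices at high temperature was proved in \cite{RFA24}, and \cite{BLMT24} showed that bounded-degree Gibbs states are separable and efficiently preparable at high temperature. The results of \cite{Ber26,BDP26} allow all-to-all interactions of bounded total strength at each qubit. These theorems hold for worst-case couplings and do not use cancellation between signs. For the transverse-field Ising model, which is stoquastic, see \cite{Vuo26}.

\paragraph{Disordered quantum systems.}
The closest earlier result is that of Cai, Zhan and Zlokapa \cite{CZZ26}. They prove a constant spectral gap for SYK at high temperature by a fermionic Bochner inequality. For that model, their conclusion is stronger than ours. Zlokapa \cite{Zlo26} gave a quasipolynomial classical algorithm for local thermal expectations in SYK, based on a cluster expansion over Wick pairs. For the quantum \(p\)-spin model, Naghdi and Anschuetz \cite{NA26} sample computational-basis measurement outcomes classically in quasipolynomial time, assuming that certain tilted partition functions have no zeros. Theorem~\ref{thm:main} gives an unconditional polynomial-time quantum sampler in its temperature range. Dissipative algorithms for lowering the energy of random local Hamiltonians are analyzed in \cite{BCD24}, and obstructions at low energy or temperature are studied in \cite{ZKA25,AGK26}.

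\paragraph{Functional inequalities and annealing.}
The criterion \eqref{eq:integrated-be} goes back to \cite{BE85}, and was developed for jump processes in \cite{BCDPP06}. Wang \cite{Wan26} combined it with the two-spin estimate to obtain optimal Glauber mixing for the SK model at \(\beta<1/2\). Square summability of random couplings has long been used in high-temperature expansions for classical spin glasses \cite{ALR87,FZ87}, and our removal of terms is in the spirit of those expansions and of the cavity method. Bounding a covariance by the energy of a flow is the usual way to estimate an \(H^{-1}\) norm. That annealing can succeed without a spectral gap is an idea we take from the classical works \cite{HMRW25,DLSS26}, which use weak Poincar\'e inequalities. Commutator forms such as \(\cD\) appear in \cite{BC25,Ber26,CZZ26}. Comparisons of the kind in Lemma~\ref{lem:comparison}, which remove an energy filter at polynomial cost, appear in \cite{CR25,BCV25}.

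\subsection{Notation}
\label{subsec:notation}

We write \(\norm\cdot\) for the operator norm and \(\norm\cdot_1,\norm\cdot_2\) for the trace and Hilbert--Schmidt norms. A \emph{contraction} is an operator of norm at most one. H\"older's inequality gives \(\norm X_\rho\le\norm X\). For a finite tuple \(V=(V_a)\) of operators, \(\norm V_2^2=\sum_a\norm{V_a}_2^2\), and multiplication by an operator acts on each entry. The three Pauli operators of qubit \(i\) form the set \(\cP_i\).

For \(F\subseteq[m]\), let \(H_F=\sum_{j\in F}J_jP_j\), acting on all \(n\) qubits, and let \(Z_F=\Tr e^{-H_F}\). The term \(j\) \emph{meets} a set \(A\) if \(S_j\cap A\ne\emptyset\). The symbol \(\E\) always denotes expectation over the couplings, and \(C\) denotes a universal constant that may change between occurrences.

If \(H=\sum_EE\,\Pi_E\) is the spectral decomposition, then
\[
f(\ad_H)X=\sum_{E,E'}f(E-E')\,\Pi_EX\Pi_{E'},\qquad X(t)=e^{\ii tH}Xe^{-\ii tH}.
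\]
Our Fourier convention is \(f(\omega)=\int\hat f(t)e^{\ii\omega t}\dd t\), so that \(f(\ad_H)X=\int\hat f(t)X(t)\dd t\).

\section{Preliminaries}
\label{sec:preliminaries}

\subsection{Words and the Dyson Expansion}
\label{subsec:words}

The following class of operators is stable under expansion in a coupling.

\begin{definition}
    A \emph{word of length \(\ell\) on \(A\subseteq[n]\)} is a deterministic sequence \(w=(t_0,Q_1,t_1,\dots,Q_q,t_q)\), where \(q\ge0\), the times \(t_l\ge0\) sum to \(\ell\), and the \emph{letters} \(Q_l\) are contractions supported on \(A\). Its value at a Hermitian operator \(K\) is
    \[
    w(K)=e^{-t_0K}Q_1e^{-t_1K}\cdots Q_qe^{-t_qK}.
    \]
    The word of length one with no letters is denoted by \(\varnothing\). For a word of length one, put \(\alpha_K(w)=\Tr w(K)/\Tr e^{-K}\).
\end{definition}

Given a Hermitian contraction \(P\), let \(w^{(r)}\) be obtained from \(w\) by inserting the letter \(P\) at \(r\) times in \([0,\ell]\), with \(w^{(0)}=w\). We write \(\Av\) for the uniform average over these times. If \(P\) is supported on \(S\), then \(w^{(r)}\) is a word of length \(\ell\) on \(A\cup S\).

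\begin{lemma}
    \label{lem:words}
    Let \(K\) be Hermitian, \(P\) a Hermitian contraction, \(w\) a word of length \(\ell\), and \(z\in\R\).
    \begin{enumerate}
        \item[(i)] \(\displaystyle w(K+zP)=\sum_{r\ge0}\frac{(-\ell z)^r}{r!}\Av w^{(r)}(K)\).
        \item[(ii)] If \(\ell=1\), then \(|\alpha_K(w)|\le1\) and \(|\alpha_{K+zP}(w)-\alpha_K(w)|\le2|z|\).
        \item[(iii)] \(\Tr e^{-K-zP}\ge e^{-z\mu}\Tr e^{-K}\), where \(\mu=\Tr(Pe^{-K})/\Tr e^{-K}\in[-1,1]\).
    \end{enumerate}
\end{lemma}

\begin{proof}
    For (i), expand each exponential in its Dyson series. The terms of total order \(r\) form an integral over the ordered \(r\)-tuples in \([0,\ell]\), a set of volume \(\ell^r/r!\). The first bound in (ii) is H\"older's inequality for Schatten norms with exponents \(1/t_l\). By (i),
    \[
    \frac{\mathrm d}{\mathrm dz}\alpha_{K+zP}(w)=-\Av\alpha_{K+zP}(w^{(1)})+\alpha_{K+zP}(w)\Av\alpha_{K+zP}(\varnothing^{(1)}),
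    \]
    which has modulus at most \(2\). Part (iii) is the Peierls--Bogoliubov inequality: the convex function \(z\mapsto\log\Tr e^{-K-zP}\) lies above its tangent at zero.
\end{proof}

\subsection{The Gibbs Sampler and Its Dirichlet Form}
\label{subsec:sampler}

We use a Lindbladian of the type introduced in \cite{CKG23,DLL25}. Put
\[
\phi(\omega)=\frac1{1+e^{\omega/2}},\qquad \chi(\omega)=e^{\omega/4}\phi(\omega)=\frac1{2\cosh(\omega/4)}=\int_\R\frac{e^{\ii\omega t}}{\cosh2\pi t}\dd t.
\]

\begin{definition}
    For \(\sigma\in\cP\), let \(L_\sigma=\phi(\ad_H)\sigma\) and \(G_\sigma=\phi(\ad_H)(L_\sigma^\dagger L_\sigma)\). The \emph{Gibbs sampler} for \(H\) is
    \[
    \cL(T)=\sum_{\sigma\in\cP}\bigl(L_\sigma TL_\sigma^\dagger-G_\sigma T-TG_\sigma^\dagger\bigr).
    \]
    Its adjoint is \(\cL^*(X)=\sum_\sigma(L_\sigma^\dagger XL_\sigma-G_\sigma^\dagger X-XG_\sigma)\), and its \emph{Dirichlet form} is
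    \[
    \cE(X)=-\Tr\bigl(\rho^{1/2}X^\dagger\rho^{1/2}\cL^*(X)\bigr).
    \]
\end{definition}

Since \(\phi(\omega)+\phi(-\omega)=1\), we have \(G_\sigma+G_\sigma^\dagger=L_\sigma^\dagger L_\sigma\). Hence \(\cL\) is a Lindbladian with jump operators \(L_\sigma\) and Hamiltonian part \(\frac1{2\ii}\sum_\sigma(G_\sigma-G_\sigma^\dagger)\). In particular, \(e^{t\cL}\) contracts the trace norm and \(e^{t\cL^*}\) contracts the operator norm. The next proposition is known for samplers of this type \cite{DLL25,RFA24,CR25}. We include the computation for our filter.

\begin{proposition}
    \label{prop:dirichlet}
    We have \(\cL(\rho)=0\), and \(\cL^*\) is self-adjoint for the inner product associated with \(\norm\cdot_\rho\). With \(\tilde\sigma=\chi(\ad_H)\sigma\),
    \[
    \cE(X)=\sum_{\sigma\in\cP}\int_\R\norm{[\tilde\sigma(t),X]}_\rho^2\frac{\dd t}{\cosh2\pi t}.
    \]
\end{proposition}

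\begin{proof}
    The identity \(e^{\omega/2}\phi(\omega)=\phi(-\omega)\) gives \(L_\sigma\rho^{1/2}=\rho^{1/2}L_\sigma^\dagger\) and \(G_\sigma\rho^{1/2}=\rho^{1/2}G_\sigma^\dagger\). Thus \(\cL(\rho^{1/2}X\rho^{1/2})=\rho^{1/2}\cL^*(X)\rho^{1/2}\). This is self-adjointness, and taking \(X=I\) gives \(\cL(\rho)=0\).

    Put \(Y=\rho^{1/4}X\rho^{1/4}\) and \(\tilde G_\sigma=\chi(\ad_H)(L_\sigma^\dagger L_\sigma)\). The operators \(\rho^{-1/4}L_\sigma\rho^{1/4}=\tilde\sigma\) and \(\rho^{-1/4}G_\sigma\rho^{1/4}=\tilde G_\sigma\) are Hermitian, so
    \[
    \cE(X)=\sum_\sigma\Tr Y^\dagger\bigl(\tilde G_\sigma Y+Y\tilde G_\sigma-\tilde\sigma Y\tilde\sigma\bigr).
    \]
    Fix \(\sigma\) and write \(L=L_\sigma\). Since \(\rho^{1/4}[\tilde\sigma(t),X]\rho^{1/4}=L(t)Y-YL(t)^\dagger\),
    \[
    \norm{[\tilde\sigma(t),X]}_\rho^2=\Tr Y^\dagger\bigl((L^\dagger L)(t)Y+Y(L^\dagger L)(t)-L(t)YL(t)-L(t)^\dagger YL(t)^\dagger\bigr).
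    \]
    Integrate against \(1/\cosh2\pi t\). The first two terms in the bracket give \(\tilde G_\sigma Y+Y\tilde G_\sigma\). For the other two, decompose \(\tilde\sigma=\sum_\omega\tilde\sigma_\omega\) into eigenvectors of \(\ad_H\). The coefficient of \(-\tilde\sigma_\omega Y\tilde\sigma_{\omega'}\) is \(2\cosh((\omega+\omega')/4)\,\chi(\omega+\omega')=1\), as required.
\end{proof}

\subsection{Simulation of Lindbladians}
\label{subsec:simulation}

A \emph{block-encoding} of an operator \(A\) with normalization \(a\) is a unitary whose block on the all-zero ancilla state is \(A/a\). Block-encodings of adjoints, products and linear combinations can be built from those of their constituents. Normalizations multiply under products, and add with the absolute values of the coefficients under linear combinations \cite{GSLW19}. We need only a weak form of the known simulation results.

\begin{theorem}[Lindbladian Simulation; see \cite{LW23,CKBG23}]
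    \label{thm:simulation}
    Suppose that the Hamiltonian part and the \(q\) jump operators of a Lindbladian \(\cL\) have block-encodings with normalization at most \(a\), given by circuits of size at most \(s\) on at most \(s\) qubits. Then \(e^{t\cL}\) can be implemented to diamond-norm error \(\xi\) by a quantum algorithm running in time \(\poly(q,a,s,t,1/\xi)\).
\end{theorem}

\section{Local Poincar\'e Inequality}
\label{sec:poincare}

Section~\ref{subsec:flow} constructs the flow and deduces Theorem~\ref{thm:criterion} from an estimate for a single coupling. That estimate is proved in Section~\ref{subsec:single-coupling}. In Section~\ref{subsec:spin-glass} we check the criterion for spin glasses.

\subsection{The Flow and Its Energy}
\label{subsec:flow}

Assume \eqref{eq:criterion} throughout this subsection. A \emph{flow} is a tuple of operators \(V=(V_\sigma)_{\sigma\in\cP}\), and its divergence is \(\dv V=\sum_\sigma[\sigma,V_\sigma]\).

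\begin{definition}
    \label{def:flow}
    For \(F\subseteq[m]\), \(A\subseteq[n]\), and a word \(w\) of length one on \(A\), define the flow \(\Xi_F(A,w)\) by recursion on \(|F|\).
    \begin{enumerate}
        \item[(a)] Suppose that no term of \(F\) meets \(A=\{i_1<\dots<i_s\}\). Let \(Q^{[0]}\) be the ordered product of the letters of \(w\), and for \(1\le l\le s\) let
        \[
        Q^{[l]}=\frac14\Bigl(Q^{[l-1]}+\sum_{\sigma\in\cP_{i_l}}\sigma Q^{[l-1]}\sigma\Bigr).
        \]
        Set \(\Xi_F(A,w)_\sigma=\frac14\sigma Q^{[l-1]}e^{-H_F}\) for \(\sigma\in\cP_{i_l}\), and set all other entries to zero.
        \item[(b)] Otherwise, let \(j\) be the smallest index in \(F\) that meets \(A\). Put \(F'=F\setminus\{j\}\) and \(A'=A\cup S_j\). With insertions of the letter \(P_j\), set
        \begin{equation}
        \begin{aligned}
            \Xi_F(A,w)=\Xi_{F'}(A,w)&+\sum_{r\ge1}\frac{(-J_j)^r}{r!}\Av\Xi_{F'}(A',w^{(r)})\\
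            &-\alpha_{H_F}(w)\sum_{r\ge1}\frac{(-J_j)^r}{r!}\Av\Xi_{F'}(A',\varnothing^{(r)}).
        \end{aligned}
        \label{eq:flow-recursion}
        \end{equation}
    \end{enumerate}
\end{definition}

By induction, for fixed couplings these flows are bounded uniformly in \(A\) and \(w\), so the series converge absolutely. The same induction shows that \(\Xi_F(A,w)\) is a measurable function of the times in \(w\) and of \((J_j)_{j\in F}\), and does not depend on any other coupling.

\begin{proposition}
    \label{prop:divergence}
    For all values of the couplings, \(\dv\Xi_F(A,w)=w(H_F)-\alpha_{H_F}(w)\,e^{-H_F}\).
\end{proposition}

\begin{proof}
    In case (a), \(H_F\) acts trivially on \(A\). Hence \(w(H_F)=Q^{[0]}e^{-H_F}\) and \(\alpha_{H_F}(w)=2^{-n}\Tr Q^{[0]}\). Passing from \(Q^{[l-1]}\) to \(Q^{[l]}\) takes the normalized partial trace over qubit \(i_l\), so \(Q^{[s]}=\alpha_{H_F}(w)I\). Since \([\sigma,\sigma Q]=Q-\sigma Q\sigma\), the entries at qubit \(i_l\) contribute \((Q^{[l-1]}-Q^{[l]})e^{-H_F}\) to the divergence. The sum over \(l\) telescopes.

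    In case (b), consider the linear map \(\Theta(T)=T-Z_{F'}^{-1}(\Tr T)e^{-H_{F'}}\). By induction, the divergence of the flow for \(F'\) and a word \(w'\) is \(\Theta(w'(H_{F'}))\). Lemma~\ref{lem:words}(i) and \(\Theta(e^{-H_{F'}})=0\) then give
    \[
    \begin{aligned}
    \dv\Xi_F(A,w)&=\Theta(w(H_F))-\alpha_{H_F}(w)\,\Theta\bigl(e^{-H_F}-e^{-H_{F'}}\bigr)\\
    &=\Theta\bigl(w(H_F)-\alpha_{H_F}(w)e^{-H_F}\bigr).
    \end{aligned}
    \]
    The last argument of \(\Theta\) is traceless, so \(\Theta\) fixes it.
\end{proof}

The energy that we ultimately need is \(Z^{-1}\|e^{H/4}Ve^{H/4}\|_2^2\). Its two outer factors also depend on the couplings. To close the induction we replace them by arbitrary words. For \(B\subseteq[n]\) and a tuple \(V\) depending on \((J_j)_{j\in F}\), define
\begin{equation}
    \norm V_{F,B}^2=\sup_{u,v}\ \E\Bigl[Z_F^{-1}\norm{u(-H_F)\,V\,v(-H_F)}_2^2\Bigr],
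    \label{eq:energy}
\end{equation}
where \(u\) and \(v\) range over words of length \(1/4\) on \(B\). The quantity \(\norm V_{F,B}\) obeys the triangle inequality and is nondecreasing in \(B\).

The following lemma plays the role of the two-spin estimate of \cite{Wan26}.

\begin{lemma}[Single-Coupling Estimate]
    \label{lem:single-coupling}
    Let \(j\in F\), \(F'=F\setminus\{j\}\), and \(B'=B\cup S_j\). Let \((V_r)_{r\ge0}\) and \((W_r)_{r\ge1}\) be tuples depending only on the couplings in \(F'\), with
    \[
    \norm{V_r}_{F',B'}\le b,\qquad\norm{W_r}_{F',B'}\le b.
    \]
    Let \(\alpha\) and \(\alpha'\) be scalar functions of the couplings in \(F\) and in \(F'\), respectively, such that \(|\alpha|,|\alpha'|\le1\) and \(|\alpha-\alpha'|\le2|J_j|\). Then
    \[
    V=\sum_{r\ge0}\frac{(-J_j)^r}{r!}V_r-\alpha\sum_{r\ge1}\frac{(-J_j)^r}{r!}W_r
    \qquad\text{satisfies}\qquad
    \norm V_{F,B}^2\le\norm{V_0}_{F',B}^2+\kappa_jb^2.
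    \]
\end{lemma}

We sum this estimate over the couplings by means of the two potentials
\[
\Phi(F,B)=\exp\Bigl(8\sum_{j\in F\text{ meeting }B}\kappa_j\Bigr),\qquad\Psi(F,B)=k\,e^{|B|/k}\,\Phi(F,B).
\]
By \eqref{eq:criterion}, \(\Phi(F,B)\le e^{|B|/k}\). Suppose that \(j\in F\) meets \(B\), and let \(F',B'\) be as in the lemma. The set \(B'\) has at most \(k\) qubits outside \(B\). Replacing \(B\) by \(B'\) therefore multiplies \(\Phi(F',\cdot)\) by at most \(e\), and \(\Psi(F',\cdot)\) by at most \(e^2<8\). Removing \(j\) from \(F\) multiplies both potentials at \(B\) by \(e^{-8\kappa_j}\). Thus, for \(\Upsilon\in\{\Phi,\Psi\}\),
\begin{equation}
    \Upsilon(F',B)+\kappa_j\Upsilon(F',B')\le(1+8\kappa_j)\Upsilon(F',B)\le\Upsilon(F,B).
    \label{eq:potential}
\end{equation}

\begin{proposition}
    \label{prop:energy}
    For all \(F\subseteq[m]\), all \(A\subseteq B\subseteq[n]\), and all words \(w\) of length one on \(A\),
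    \[
    \norm{w(H_F)}_{F,B}^2\le\Phi(F,B),\qquad\norm{\Xi_F(A,w)}_{F,B}^2\le\Psi(F,B).
    \]
\end{proposition}

\begin{proof}
    We prove the first bound by induction on \(|F|\), for all \(B\) and \(w\) at once. If no term of \(F\) meets \(B\), then all letters commute with \(H_F\). In that case \(u(-H_F)w(H_F)v(-H_F)=Qe^{-H_F/2}\) for a contraction \(Q\), and \(\|Qe^{-H_F/2}\|_2^2\le Z_F\). Otherwise, choose \(j\in F\) meeting \(B\). By Lemma~\ref{lem:words}(i), we may apply Lemma~\ref{lem:single-coupling} with
    \[
    V_r=\Av w^{(r)}(H_{F'}),\qquad W_r=0,\qquad\alpha=\alpha'=0.
    \]
    The induction hypothesis and Minkowski's inequality allow \(b^2=\Phi(F',B')\), and they give \(\norm{V_0}_{F',B}^2\le\Phi(F',B)\). Inequality \eqref{eq:potential} completes the step.

    For the second bound we again use induction on \(|F|\), for all \(A\), \(B\) and \(w\). In case (a) of Definition~\ref{def:flow}, the flow has at most \(3|A|\) nonzero entries. Each is \(1/4\) times the value at \(H_F\) of a word of length one on \(A\). The first bound gives
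    \[
    \norm{\Xi_F(A,w)}_{F,B}^2\le\frac{3|A|}{16}\,\Phi(F,B)\le\Psi(F,B).
    \]
    In case (b), the chosen term \(j\) meets \(B\), and \(A'\subseteq B'\). The recursion \eqref{eq:flow-recursion} has the form required by Lemma~\ref{lem:single-coupling}, with
    \[
    V_0=\Xi_{F'}(A,w),\qquad V_r=\Av\Xi_{F'}(A',w^{(r)}),\qquad W_r=\Av\Xi_{F'}(A',\varnothing^{(r)})\qquad(r\ge1),
    \]
    and with \(\alpha=\alpha_{H_F}(w)\), \(\alpha'=\alpha_{H_{F'}}(w)\). The hypotheses on \(\alpha,\alpha'\) hold by Lemma~\ref{lem:words}(ii). By induction we may take \(b^2=\Psi(F',B')\), and \(\norm{V_0}_{F',B}^2\le\Psi(F',B)\). We conclude with \eqref{eq:potential}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
    Let \(w=(0,O,1)\) and \(V=\Xi_{[m]}(A,w)/Z\). By Proposition~\ref{prop:divergence}, \(\dv V=(O-\avg O)\rho\). Hence
    \[
    \avg{XO}-\avg X\avg O=\sum_\sigma\Tr\bigl([X,\sigma]V_\sigma\bigr)=\sum_\sigma\Tr\bigl(\rho^{1/4}[X,\sigma]\rho^{1/4}\cdot\rho^{-1/4}V_\sigma\rho^{-1/4}\bigr).
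    \]
    The Cauchy--Schwarz inequality proves the claim with
    \[
    M_O^2=\|\rho^{-1/4}V\rho^{-1/4}\|_2^2=Z^{-1}\|e^{H/4}\,\Xi_{[m]}(A,w)\,e^{H/4}\|_2^2.
    \]
    Taking words without letters in \eqref{eq:energy}, Proposition~\ref{prop:energy} gives \(\E M_O^2\le\Psi([m],A)\le ke^{2|A|/k}\).
\end{proof}

\subsection{The Single-Coupling Estimate}
\label{subsec:single-coupling}

There are four factors to expand: the tuple \(V\), the two outer words, and the normalization. We need an explicit formula for none of the coefficients. What matters is that the linear coefficient does not depend on the coupling being removed.

\begin{proof}[Proof of Lemma~\ref{lem:single-coupling}]
    Write \(K=H_{F'}\) and \(P=P_j\), and fix words \(u,v\) of length \(1/4\) on \(B\). Freeze \(J_j=z\) and put \(x=|z|\). By independence, the couplings in \(F'\) keep their law. Let \(\cH\) be the Hilbert space of tuples \(y\) depending on those couplings, with \(\norm y_\cH^2=\E\norm y_2^2\). With \(\mu\) as in Lemma~\ref{lem:words}(iii), define
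    \[
    y(z)=Z_{F'}^{-1/2}\,e^{z\mu/2}\,u(-K-zP)\,V\,v(-K-zP).
    \]
    That lemma gives \(Z_F^{-1}\norm{u(-H_F)Vv(-H_F)}_2^2\le\norm{y(z)}_2^2\) pointwise. It is therefore enough to bound the average of \(\norm{y(z)}_\cH^2\) over the law of \(J_j\).

    Rewrite \(V\) as
    \[
    V=V_0-z(V_1-\alpha'W_1)+z(\alpha-\alpha')W_1+\sum_{r\ge2}\frac{(-z)^r}{r!}(V_r-\alpha W_r).
    \]
    We assign order two to the term \(z(\alpha-\alpha')W_1\), whose coefficient is at most \(2x^2\) in modulus. Every other term has the order of its explicit power of \(z\). The scalar coefficients have deterministic bounds whose sum at order \(r\) is the term of degree \(r\) in
    \[
    1+2x+2x^2+2\sum_{r\ge2}\frac{x^r}{r!}.
    \]
    That term is at most \((3x)^r/r!\).

    Next expand \(e^{z\mu/2}\) in its Taylor series, and expand the two outer words by Lemma~\ref{lem:words}(i). The coefficients of these three series are dominated, order by order, by those of \(e^{x/2}\), \(e^{x/4}\) and \(e^{x/4}\). This writes \(y(z)\) as a sum of scalar multiples of averages of tuples
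    \[
    Z_{F'}^{-1/2}\,u'(-K)\,U\,v'(-K),
    \]
    where \(u',v'\) are words of length \(1/4\) on \(B'\) and \(U\) is one of the \(V_r\) or \(W_r\). Each such tuple has \(\cH\)-norm at most \(b\). The scalars may be random, but their deterministic bounds at total order \(r\) sum to at most \((4x)^r/r!\).

    The terms of orders zero and one do not involve \(\alpha\), so they depend on \(z\) only through the explicit power. Consequently \(y(z)=y_0+zy_1+y_2(z)\), where \(y_0,y_1\in\cH\) do not depend on \(z\), and
    \[
    \norm{y_0}_\cH\le\norm{V_0}_{F',B}\le b,\qquad\norm{y_1}_\cH\le4b,\qquad\norm{y_2(z)}_\cH\le b\psi,\qquad\psi=e^{4x}-1-4x.
    \]
    Expand the square and keep the linear term with its sign:
    \[
    \begin{aligned}
        \norm{y(z)}_\cH^2&\le\norm{y_0}_\cH^2+2z\operatorname{Re}\langle y_0,y_1\rangle_\cH+b^2\bigl(16x^2+2(1+4x)\psi+\psi^2\bigr)\\
        &=\norm{y_0}_\cH^2+2z\operatorname{Re}\langle y_0,y_1\rangle_\cH+b^2\bigl(e^{8x}-1-8x\bigr).
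    \end{aligned}
    \]
    Since \(e^{-8x}\ge1-8x\), the last bracket is at most \(2(\cosh8z-1)\). Now average over \(z=J_j\). The linear term contributes at most \(8b^2|\E J_j|\), so the result is at most \(\norm{V_0}_{F',B}^2+\kappa_jb^2\). Taking the supremum over \(u\) and \(v\) finishes the proof.
\end{proof}

\subsection{Spin Glass Estimates}
\label{subsec:spin-glass}

\begin{lemma}
    \label{lem:subgaussian}
    Every spin glass at inverse temperature \(0\le\beta\le1/(25\sqrt k)\) satisfies \eqref{eq:criterion}.
\end{lemma}

\begin{proof}
    By \eqref{eq:spin-glass}, \(\E J_j=0\) and \(\E\cosh(8J_j)\le e^{32\beta^2v_j}\). Since \(v_j\le1\), we have \(32\beta^2v_j\le32/625\), and so
    \[
    \kappa_j\le64\beta^2v_j\,e^{32/625}\le68\beta^2v_j.
    \]
    The sum over the terms containing a given qubit is at most \(68/(625k)<1/(8k)\).
\end{proof}

\begin{remark}
    \label{rem:sharp}
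    For \(X=\sum_ic_i\sigma_i^z\) we have \(\cD(X)\le8\sum_i|c_i|^2\). Optimizing over \(c\) in Theorem~\ref{thm:criterion} bounds the spin-glass susceptibility:
    \[
    \E\sum_{i=1}^n\bigl|\avg{\sigma_i^z\sigma_1^z}-\avg{\sigma_i^z}\avg{\sigma_1^z}\bigr|^2\le8k\,e^{2/k}.
    \]
    Such a bound fails for the classical SK model \(H=\beta n^{-1/2}\sum_{i<i'}g_{ii'}\sigma_i^z\sigma_{i'}^z\) when \(\beta>2\). Indeed, \(\avg{\sigma_i^z}=0\) by symmetry. Gaussian integration by parts and the operator norm of the coupling matrix give
    \[
    \frac{\beta^2(n-1)}2\bigl(1-\E\avg{\sigma_1^z\sigma_2^z}^2\bigr)=-\E\avg H\le(\beta+o(1))n.
    \]
    Thus \(\E\avg{\sigma_1^z\sigma_2^z}^2\ge1-2/\beta-o(1)\), and the susceptibility has order \(n\).
\end{remark}

\section{Polynomial-Time Preparation}
\label{sec:preparation}

In this section we assume \eqref{eq:criterion}. We will use two of its consequences. First, it also holds for \(sH\) whenever \(s\in[0,1]\). Second, \(\E J_j^4\le1\), because \(2(\cosh y-1)\ge y^4/12\) and \(\kappa_j\le1/8\).

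\subsection{Relaxation of Local Perturbations}
\label{subsec:relaxation}

The form \(\cD\) involves the Pauli operators themselves, whereas \(\cE\) involves their filtered versions. The filter suppresses large energy transfers. We control those transfers by
\[
R_\sigma=\|\rho^{-1/4}\sigma\rho^{3/4}\|_2^2,\qquad R=\sum_{\sigma\in\cP}\sqrt{1+R_\sigma}\ \ge1.
\]
We have \(R_\sigma=Z^{-1}\|e^{H/4}(\sigma e^{-H})e^{H/4}\|_2^2\), so the first bound of Proposition~\ref{prop:energy} gives \(\E R_\sigma\le e^{1/k}\le3\). By Cauchy--Schwarz,
\begin{equation}
    \E R^2\le36n^2.
    \label{eq:R}
\end{equation}

\begin{lemma}
    \label{lem:comparison}
    For all values of the couplings, all contractions \(X\), and all \(\eta\in(0,1]\),
    \[
    \cD(X)\le\frac4\eta\,\cE(X)+C\eta^{1/3}R.
    \]
\end{lemma}

\begin{proof}
    Let \(f(\omega)=1/(1+\eta\cosh(\omega/2))\). We split \(\sigma=f(\ad_H)\sigma+D_\sigma\) and treat the two parts separately.

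    For the first part, put \(h=f/\chi\), so that \(f(\ad_H)\sigma=\int\hat h(t)\tilde\sigma(t)\dd t\). On the strip \(|\operatorname{Im}\omega|\le\pi\) we have \(\operatorname{Re}\cosh(\omega/2)\ge0\). Hence \(h\) is analytic on the strip, and it decays exponentially there. For real \(\omega\),
    \[
    |h(\omega\pm\ii\pi)|^2=\frac{2\cosh(\omega/2)}{1+\eta^2\sinh^2(\omega/2)}.
    \]
    The substitution \(y=\sinh(\omega/2)\) shows that this function has integral \(4\pi/\eta\). Shifting the contour and applying Plancherel's theorem gives \(\int|\hat h(t)|^2\cosh(2\pi t)\dd t=2/\eta\). By Cauchy--Schwarz in \(t\) and Proposition~\ref{prop:dirichlet},
    \begin{equation}
        \sum_\sigma\norm{[f(\ad_H)\sigma,X]}_\rho^2\le\frac2\eta\,\cE(X).
        \label{eq:low-frequency}
    \end{equation}

    The remainder \(D_\sigma\) is Hermitian, since \(f\) is real and even. We have \(|f'|\le f/2\) and \(f^2\le(\eta\cosh(\omega/2))^{-1/3}\). Therefore
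    \[
    \norm{D_\sigma}\le1+\|\hat f\|_{L^1}\le1+C\bigl(\norm f_{L^2}+\norm{f'}_{L^2}\bigr)\le C\eta^{-1/6}.
    \]
    Also \((1-f)^2\le\eta\cosh(\omega/2)\), which gives
    \[
    \begin{aligned}
        \|D_\sigma\rho^{1/2}\|_2^2&\le\eta\sum_{E,E'}\cosh\Bigl(\frac{E-E'}2\Bigr)\frac{e^{-E'}}Z\norm{\Pi_E\sigma\Pi_{E'}}_2^2\\
        &=\frac\eta2\bigl(R_\sigma+\norm\sigma_\rho^2\bigr)\le\eta(1+R_\sigma).
    \end{aligned}
    \]
    For a contraction \(X\),
    \[
    \norm{D_\sigma X}_\rho^2=\Tr\bigl(X\rho^{1/2}X^\dagger\cdot D_\sigma\rho^{1/2}D_\sigma\bigr)\le\|D_\sigma\rho^{1/2}D_\sigma\|_2\le\norm{D_\sigma}\,\|D_\sigma\rho^{1/2}\|_2.
    \]
    The same bound holds for \(XD_\sigma\), because \(\norm\cdot_\rho\) is invariant under adjoints. Thus \(\norm{[D_\sigma,X]}_\rho^2\le C\eta^{1/3}\sqrt{1+R_\sigma}\). Sum over \(\sigma\) and combine with \eqref{eq:low-frequency}, using \((a+b)^2\le2a^2+2b^2\).
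\end{proof}

\begin{proposition}
    \label{prop:relaxation}
    For \(O\) and \(M_O\) as in Theorem~\ref{thm:criterion}, and all \(t\ge1\),
    \[
    \bigl\|e^{t\cL}\bigl((O-\avg O)\rho\bigr)\bigr\|_1\le C\,M_O\,R^{1/2}\,t^{-1/8}.
    \]
\end{proposition}

\begin{proof}
    Let \(X\) be a contraction and \(X_t=e^{t\cL^*}X\). Then \(X_t\) is a contraction. By Proposition~\ref{prop:dirichlet}, \(-\cL^*\) is positive semidefinite, so the spectral theorem gives
    \[
    \cE(X_t)\le\sup_{\lambda\ge0}\lambda e^{-2\lambda t}\,\norm X_\rho^2\le\frac1t.
    \]
    Lemma~\ref{lem:comparison} with \(\eta=t^{-3/4}\) yields \(\cD(X_t)\le CRt^{-1/4}\). By Theorem~\ref{thm:criterion},
    \[
    \bigl|\Tr\bigl(X\,e^{t\cL}((O-\avg O)\rho)\bigr)\bigr|=\bigl|\avg{X_tO}-\avg{X_t}\avg O\bigr|\le CM_OR^{1/2}t^{-1/8}.
    \]
    The supremum of the left side over contractions \(X\) is the trace norm.
\end{proof}

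\subsection{Annealing and Its Implementation}
\label{subsec:annealing}

For \(s\in[0,1]\), let \(\rho_s\), \(\avg\cdot_s\) and \(\cL_s\) be the Gibbs state, thermal expectation and Gibbs sampler for \(sH\). Given an integer \(N\ge1\) and a time \(t\ge1\), define
\[
\tau_0=2^{-n}I,\qquad\tau_l=e^{t\cL_{l/N}}(\tau_{l-1})\quad(1\le l\le N).
\]

\begin{proposition}
    \label{prop:annealing}
    The final state satisfies
    \[
    \E\norm{\tau_N-\rho}_1\le\frac{m^2}N+Cm\sqrt{kn}\;t^{-1/8}.
    \]
\end{proposition}

\begin{proof}
    The map \(e^{t\cL_s}\) contracts the trace norm and fixes \(\rho_s\). Since \(\tau_0=\rho_0\),
    \[
    \norm{\tau_N-\rho}_1\le\sum_{l=1}^N\bigl\|e^{t\cL_{l/N}}\bigl(\rho_{(l-1)/N}-\rho_{l/N}\bigr)\bigr\|_1.
    \]
    Differentiation gives \(\partial_s\rho_s=-(H-\avg H_s)\rho_s\) and \(\norm{\partial_s^2\rho_s}_1\le2\norm H^2\). By Taylor's theorem at \(s=l/N\), the \(l\)-th summand is at most
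    \[
    \frac{\norm H^2}{N^2}+\frac1N\sum_{j=1}^m|J_j|\,\bigl\|e^{t\cL_s}\bigl((P_j-\avg{P_j}_s)\rho_s\bigr)\bigr\|_1.
    \]
    We have \(\E\norm H^2\le m^2\). Apply Proposition~\ref{prop:relaxation} to the Hamiltonian \(sH\) with \(O=P_j\). For the corresponding variables \(M_O\) and \(R\), H\"older's inequality and \eqref{eq:R} give
    \[
    \E\bigl[|J_j|M_OR^{1/2}\bigr]\le(\E J_j^4)^{1/4}(\E M_O^2)^{1/2}(\E R^2)^{1/4}\le C\sqrt{kn}.
    \]
    Summing over \(j\) and \(l\) proves the claim.
\end{proof}

It remains to implement the channels. As usual, the couplings and the matrix entries of the local terms are available to any requested precision.

\begin{lemma}
    \label{lem:implementation}
    Fix \(k\), and let \(\Lambda\ge1+\sum_j|J_j|\). For \(s\in[0,1]\), the channel \(e^{t\cL_s}\) can be implemented to diamond-norm error \(\xi\) in time \(\poly(n,m,\Lambda,t,1/\xi)\).
\end{lemma}

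\begin{proof}
    The spectrum of \(\ad_{sH}\) lies in \([-2\Lambda,2\Lambda]\). Extend the restriction of \(\phi\) to this interval, by reflection at the endpoints, to a continuous function of period \(8\Lambda\). Its derivative has total variation at most \(C\) over a period. Its Fourier coefficients therefore satisfy \(|c_0|\le1\) and \(|c_l|\le C\Lambda/l^2\) for \(l\ne0\), and they can be computed by quadrature. For every operator \(X\),
    \[
    \phi(\ad_{sH})X=\sum_{l\in\mathbb Z}c_l\,e^{\ii\theta_lsH}Xe^{-\ii\theta_lsH},\qquad\theta_l=\frac{\pi l}{4\Lambda}.
    \]
    The coefficients have total modulus at most \(C\Lambda\), and truncation to \(|l|\le l_0\) costs at most \(C\Lambda\norm X/l_0\).

    Controlled evolution under \(sH\) can be implemented by a product formula, in time polynomial in \(m\), \(\Lambda\), the evolution time and the inverse error \cite{Llo96}. Apply the truncated series first to \(X=\sigma\) and then to \(X=L_\sigma^\dagger L_\sigma\). For any \(\zeta>0\), this gives block-encodings of operators within distance \(\zeta\) of \(L_\sigma\) and \(G_\sigma\). Their normalizations are \(\poly(\Lambda)\), and their circuits have size \(\poly(n,m,\Lambda,1/\zeta)\).

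    Using these operators for the jumps and in the Hamiltonian part \(\frac1{2\ii}\sum_\sigma(G_\sigma-G_\sigma^\dagger)\) defines a Lindbladian \(\cL'\) with \(\norm{\cL'-\cL_s}_\diamond\le n\poly(\Lambda)\,\zeta\). By Duhamel's formula, the two semigroups at time \(t\) differ by at most \(t\) times this amount. Choose \(\zeta\) so that the difference is at most \(\xi/2\), and apply Theorem~\ref{thm:simulation} to \(\cL'\) with error \(\xi/2\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
    By Lemma~\ref{lem:subgaussian}, it is enough to prove the conclusion under \eqref{eq:criterion}. Take
    \[
    N=\Bigl\lceil\frac{8m^2}{\eps\delta}\Bigr\rceil,\qquad t=\Bigl(\frac{C_1m\sqrt{kn}}{\eps\delta}\Bigr)^8,\qquad\Lambda=\frac{2(m+1)}\delta,
    \]
    with \(C_1\) a large universal constant. Proposition~\ref{prop:annealing} gives \(\E\norm{\tau_N-\rho}_1\le\eps\delta/4\). Also \(\E[1+\sum_j|J_j|]\le m+1\). By Markov's inequality, with probability at least \(1-\delta\) we have both
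    \[
    \norm{\tau_N-\rho}_1\le\frac\eps2\qquad\text{and}\qquad1+\sum_j|J_j|\le\Lambda.
    \]
    The algorithm stops if the second inequality fails. Otherwise it prepares the maximally mixed state and applies the \(N\) channels, each to error \(\eps/(2N)\), using Lemma~\ref{lem:implementation}. On the event above, its output is within trace distance \(\eps\) of \(\rho\). The total time is \(\poly(n,m,1/\eps,1/\delta)\).
\end{proof}

\begin{corollary}
    \label{cor:partition}
    Fix \(k\) and assume \eqref{eq:criterion}. There is a quantum algorithm running in time \(\poly(n,m,1/\eps,1/\delta)\) that estimates \(\log Z\) to additive error \(\eps\), with probability at least \(1-\delta\) over the couplings and its own measurements.
\end{corollary}

\begin{proof}
    With probability at least \(1-\delta/3\), we have \(\sum_j|J_j|\le\Lambda\) for \(\Lambda=3m/\delta\). On this event use
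    \[
    \log Z=n\log2-\int_0^1\sum_jJ_j\avg{P_j}_s\dd s.
    \]
    The integrand is \(\Lambda^2\)-Lipschitz in \(s\). A Riemann sum with \(q=\lceil2\Lambda^2/\eps\rceil\) equally spaced points therefore has error at most \(\eps/2\). At each point, apply the preparation algorithm to \(sH\) with accuracy \(\eps/(4\Lambda)\) and failure probability \(\delta/(3q)\). Repeated preparation and measurement then estimate every \(\avg{P_j}_s\) to within \(\eps/(2\Lambda)\). By Hoeffding's inequality, polynomially many repetitions make the total probability of a sampling failure at most \(\delta/3\).
\end{proof}

\section*{Statement on AI Use}

The results, proofs and text of this paper were produced by an AI system. They have not yet been checked by a human reader.

\end{document}
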